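\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cp}{Cap}

\title{On the Removable Singularities of Entropy Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue of Vitushkin's conjecture for scalar conservation laws in $d$ space dimensions: a closed space-time set of $\sigma$-finite $\cH^d$ measure is removable for bounded entropy solutions if and only if it is purely unrectifiable. This holds for every $C^1$ flux which is not affine in any direction on any interval, and for no other $C^1$ flux. Arbitrary compact sets are removable exactly when certain subadditive capacities vanish. For the Burgers equation, every compact set of dimension larger than $d$ is non-removable. When $d=1$ we find the sharp gauge: positive Hausdorff measure for $r(\log 1/r)^{-\beta}$ excludes removability if and only if $\beta>2$.
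\end{abstract}

\maketitle

\noindent\textbf{MSC (2020):} 35L65 - 35B60 - 28A75 - 28A78.

\section{Introduction}

Let $\Omega\subset\R\times\R^d$, $d\geq1$, be an open set and let $f\in C^1(\R;\R^d)$. We consider the scalar conservation law
\begin{equation}\label{CL}
\partial_tu+\operatorname{div}_xf(u)=0\qquad\text{in }\Omega .
\end{equation}
Set $A(v)=(v,f(v))$ and $a=A'$, and write $\Div$ for the space-time divergence. A function $u\in L^\infty(\Omega)$ is an \emph{entropy solution} in the sense of Kruzhkov \cite{Kr} if
\begin{equation}\label{entropy}
\Div A(u\vee k)\leq0\leq\Div A(u\wedge k)\qquad\text{for all }k\in\R .
\end{equation}
Solutions are often built, or known to be admissible, only away from an exceptional set. One then has to decide whether that set can hide a source of mass or of entropy.

\begin{definition}[Removable sets]
A closed set $E\subset\R^{1+d}$ is removable if, for every open set $\Omega$, every $u\in L^\infty(\Omega)$ which is an entropy solution in $\Omega\setminus E$ is an entropy solution in $\Omega$.
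\end{definition}

The corresponding question for bounded analytic functions is Painlev\'e's problem. There, Vitushkin's conjecture asserts that a compact set of finite length is removable exactly when it is purely unrectifiable. One implication follows from the work of Calder\'on \cite{Ca}, and the other is a theorem of David \cite{Da}. Tolsa \cite{To} showed that analytic capacity can be tested on positive measures and is semiadditive, which extends the result to sets of $\sigma$-finite length. Nazarov, Tolsa and Volberg \cite{NTV} treated Lipschitz harmonic functions in all dimensions.

For \eqref{CL}, a cutoff argument shows that sets with $\cH^d(E)=0$ are removable. The same mechanism prevents the divergence of a bounded field, and thus the entropy dissipation, from charging $\cH^d$-null sets \cite{Si,DDI}. The divergence structure alone gives nothing more, since a compact set is removable for bounded divergence-free fields only if it is $\cH^d$-null \cite{PT}. We know of no earlier characterization of removability for \eqref{CL} at or above this critical size.

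Here we give a complete answer for sets of $\sigma$-finite measure. We then ask how large a removable set can be for the Burgers equation.

\subsection{General fluxes}
We call $f$ \emph{nondegenerate} if
\begin{equation}\label{ND}
v\mapsto\xi\cdot A(v)\ \text{ is not constant on any open interval, for every }\xi\in\R^{1+d}\setminus\{0\}.
\end{equation}
A set is \emph{purely unrectifiable} if it meets every $C^1$ hypersurface of $\R^{1+d}$ in an $\cH^d$-null set.

\begin{theorem}[Sets of critical dimension]\label{t:main}
Let $d\geq1$ and $f\in C^1(\R;\R^d)$.
\begin{itemize}
\item[(i)] If $f$ is nondegenerate, a closed set of $\sigma$-finite $\cH^d$ measure is removable if and only if it is purely unrectifiable.
\item[(ii)] Otherwise, there is a compact, purely unrectifiable set of finite $\cH^d$ measure which is not removable.
\end{itemize}
\end{theorem}

Note that $u$ is not assumed to be a weak solution across $E$, and that its entropy productions need not a priori be measures near $E$. We deal with this in Theorem \ref{t:cap}, which holds for all compact sets and all $C^1$ fluxes: a non-removable set always supports a source of one sign. This reduction plays the role of Tolsa's theorem, although the comparison principle makes it far easier.

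The closest earlier work is the structure theorem of De Lellis, Otto and Westdickenberg \cite{DOW}. They prove that the set where the entropy production has positive upper $d$-density is rectifiable, provided that $f\in C^{2,1}$ and that each set $\{v:\xi\cdot a(v)=0\}$, $\xi\neq0$, is Lebesgue null. See \cite{AMT} for recent developments in one space dimension. Theorem \ref{t:rect} below proves rectifiability for all $C^1$ fluxes satisfying \eqref{ND}, which is what makes Theorem \ref{t:main} an exact dichotomy. We take from \cite{DOW} the blow-up to ``split states'', their monotonicity along characteristic directions, and the use of continuity in the scale. We avoid the classification of split states, and with it any use of $f''$.

\subsection{The Burgers equation}
We now take
\begin{equation}\label{burgers}
f(u)=\Big(\frac{u^2}{2},\dots,\frac{u^{d+1}}{d+1}\Big),\qquad\gamma=\frac{2}{d^2+d+2}.
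\end{equation}
We denote by $\cH^h$ the Hausdorff measure with gauge $h$.

\begin{theorem}[Larger sets]\label{t:burgers}
Let $f$ be given by \eqref{burgers}. Let $h(r)=r^d\theta(r)$, where $\theta:(0,1]\to(0,1]$ is continuous and non-decreasing.
\begin{itemize}
\item[(i)] If $\int_0^1\theta(r)^\gamma\,\frac{dr}{r}<\infty$, no compact set with $\cH^h(E)>0$ is removable.
\item[(ii)] Let $d=1$, so that $\gamma=\frac12$. If $\int_0^1\theta(r)^{1/2}\,\frac{dr}{r}=\infty$ and $\theta(r)\leq C\theta(r^2)$ for all $r$, there is a removable compact set with $\cH^h(E)>0$.
\end{itemize}
\end{theorem}

In particular, $d$ is the critical Hausdorff dimension. Part (i) rests on an $L^\infty$ bound by a potential of Wolff type, in the spirit of Kilpel\"ainen and Mal\'y \cite{KM}. We derive it from the dispersive estimate of Serre and Silvestre \cite{SS}. In part (ii), the set is arranged so that, at many scales, its later portions lie in the wake of the earlier ones.

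\begin{remark}[Comparison with analytic capacity]
Let $d=1$ and $h(r)=r(\log e/r)^{-2}$. Since $\int_0^1h(r)r^{-2}\,dr<\infty$, a Frostman measure for $h$ has bounded Cauchy transform. The set given by (ii) is therefore removable for the Burgers equation, but not for bounded analytic functions. By Theorem \ref{t:main} and \cite{Da,To}, the two notions agree on compact sets of $\sigma$-finite length.
\end{remark}

We do not claim that the exponent $\gamma$ is optimal when $d\geq2$. Beyond sets of $\sigma$-finite measure, our characterization is in terms of capacity and is not geometric.

\section{Analytic and measure theoretic tools}

Points of $\R^{1+d}$ are denoted by $z=(t,x)$, and $N_\tau(F)$ is the open $\tau$-neighbourhood of a set $F$.

\subsection{Subsolutions and supersolutions}
A bounded function is a \emph{subsolution} if it satisfies the first inequality in \eqref{entropy} for all $k$, and a \emph{supersolution} if it satisfies the second. The change $u\mapsto-u$, $f(v)\mapsto-f(-v)$ exchanges the two notions and preserves \eqref{ND}.

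We freely use Kruzhkov's theory \cite{Kr} for the Cauchy problem: existence, continuity in time with values in $L^1_{\rm loc}$, and comparison and $L^1$ stability in cones of dependence. His doubling of variables, applied to the one-sided entropies, gives the following standard fact.

\begin{lemma}[Kato inequality]\label{l:kato}
If $u$ is a subsolution and $w$ is a supersolution in $\Omega$, then $\Div\big(A(u\vee w)-A(w)\big)\leq0$ in $\Omega$.
\end{lemma}

Let $u$ be a supersolution with values in $[c,M]$. Then $\mu_v=\Div A(u\wedge v)$ is a non-negative measure for every $v$. As in \cite{Si,DDI}, testing it with a cutoff between $B_r(z)$ and $B_{2r}(z)\subset\Omega$ gives
\begin{equation}\label{growth}
\mu_v(B_r(z))\leq Cr^d,\qquad C=C(d,f,c,M).
\end{equation}
In particular $\mu_v\ll\cH^d$. The next statement is a special case of a theorem of Panov \cite{Pa}. By \eqref{growth}, it applies to every bounded sequence of supersolutions.

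\begin{theorem}[Compactness]\label{t:panov}
Assume \eqref{ND}. Let $(u_j)$ be bounded in $L^\infty(\Omega)$, and suppose that for each $k$ the distributions $\Div A(u_j\wedge k)$ are measures, locally bounded uniformly in $j$. Then $(u_j)$ is precompact in $L^1_{\rm loc}(\Omega)$.
\end{theorem}

We also need the estimate of Serre and Silvestre \cite{SS}.

\begin{theorem}[Dispersion]\label{t:SS}
For the flux \eqref{burgers}, the entropy solution with datum $u_0\in L^1\cap L^\infty(\R^d)$ satisfies
$\|u(t)\|_{L^\infty}\leq C_d\big(t^{-d}\|u_0\|_{L^1}\big)^\gamma$ for all $t>0$.
\end{theorem}

\subsection{Unrectifiable sets and Frostman measures}
For a line $V$ through the origin and $0<s<1$, set
$$\mathcal C(z,V,s)=\{y:\dist(y-z,V)<s|y-z|\}.$$
We recall two classical facts; see \cite[Corollary 15.16]{Ma} and \cite[Chapter II]{Car} respectively.

\begin{lemma}[Conical densities]\label{l:cone}
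Let $F$ be a purely unrectifiable Borel set with $\cH^d(F)<\infty$, and fix $V$ and $s$. Then, for $\cH^d$-a.e.\ $z\in F$,
$$\limsup_{r\to0}r^{-d}\,\cH^d\big(F\cap B_r(z)\cap\mathcal C(z,V,s)\big)>0 .$$
\end{lemma}

\begin{lemma}[Frostman]\label{l:frostman}
A compact set has positive $\cH^h$ measure if and only if it supports a non-zero positive measure $\nu$ with $\nu(B_r(z))\leq h(r)$ for all $z$ and all $r\leq1$.
\end{lemma}

\section{Capacity and removability}\label{s:cap}

In this section $f$ is an arbitrary $C^1$ flux. Fix a compact set $F$ and levels $c<M$. For $\tau>0$ we define $w_\tau:\R^{1+d}\to[c,M]$ by the following splitting scheme for the obstacle problem on $F$. The function $w_\tau$ equals $c$ in the far past and solves \eqref{CL} between consecutive times of $\tau\Z$. At each time $s\in\tau\Z$ it is reset to $M$ on
$$R_s=\{x:(s,x)\in N_{\sqrt\tau}(F)\}.$$

All resets go upwards, so $w_\tau$ is a supersolution in $\R^{1+d}$. It is an entropy solution outside $\overline{N_{\sqrt\tau}(F)}$, and $w_\tau-c$ has bounded support in $\{t\leq T\}$ for every $T$. We always take $\tau$ so small that $(2+\max_{[c,M]}|f'|)\tau<\sqrt\tau$. Finite speed of propagation then gives
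\begin{equation}\label{full}
w_\tau=M\quad\text{in }N_\tau(F).
\end{equation}
For large $T$, the total mass of the measure $\Div A(w_\tau)$ is
\begin{equation}\label{mass}
m_\tau(F;c,M)=\int(w_\tau(T,x)-c)\,dx=\sum_{s\in\tau\Z}\int_{R_s}\big(M-w_\tau(s-,x)\big)\,dx .
\end{equation}

\begin{definition}[Capacity]
We set $\Cp^+(F;c,M)=\lim_{\tau\to0}m_\tau(F;c,M)$. The capacity $\Cp^-(F;c,M)$ is defined symmetrically, starting from $M$ and resetting to $c$. Both are set to zero if $c\geq M$.
\end{definition}

\begin{theorem}\label{t:cap}
A compact set $E$ is removable if and only if $\Cp^\pm(E;c,M)=0$ for all $c<M$.
\end{theorem}

The point is that $w_\tau$ acts as a nonlinear cutoff. Let $K\subset N_\tau(F)$ be compact, and let $u\leq M$ be bounded in $\Omega$ and a subsolution in $\Omega\setminus K$. Then
\begin{equation}\label{cutoff}
\Div\big(A(u\vee w_\tau)-A(w_\tau)\big)\leq0\qquad\text{in all of }\Omega .
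\end{equation}
Indeed, this holds in $\Omega\setminus K$ by Lemma \ref{l:kato}, while the vector field vanishes in $N_\tau(F)$ by \eqref{full}. If moreover $\Omega=\R^{1+d}$ and $u=c$ in the far past, integrating \eqref{cutoff} over cones gives $u\leq w_\tau$.

\begin{proposition}\label{p:cap}
The limit defining $\Cp^+$ exists, and the following hold.
\begin{itemize}
\item[(i)] There is a supersolution $w:\R^{1+d}\to[c,M]$ which is an entropy solution outside $F$, and such that $\Div A(w)$ has total mass $\Cp^+(F;c,M)$.
\item[(ii)] $\Cp^+(F;c',M')\leq\Cp^+(F;c,M)$ whenever $[c',M']\subset[c,M]$.
\item[(iii)] $\Cp^+(F_1\cup F_2;c,M)\leq\Cp^+(F_1;c,M)+\Cp^+(F_2;c,M)$.
\end{itemize}
\end{proposition}

\begin{proof}
If $\sqrt\sigma<\tau$, the observation above gives $w_\sigma\leq w_\tau$, hence $m_\sigma\leq m_\tau$. So the limit exists. Along a sequence with $\sqrt{\tau_{j+1}}<\tau_j$, the functions $w_{\tau_j}$ decrease to some $w$. The inequalities \eqref{entropy} pass to the limit wherever they hold, and the measures $\Div A(w_{\tau_j})$ are supported in a fixed compact set. This proves (i).

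By comparison, $w_\tau$ is non-decreasing in $c$, in $M$ and in $F$. The first expression in \eqref{mass} shows that $m_\tau$ is non-decreasing in $M$, and the second that it is non-increasing in $c$. This proves (ii).

Finally, the scheme for $F_1\cup F_2$ dominates the scheme for each $F_i$. It therefore adds no more mass than the latter on the reset sets of $F_i$, which proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cap}]
If $E$ is removable, the function $w$ of Proposition \ref{p:cap}(i) is a weak solution in $\R^{1+d}$. Hence $\Cp^+(E;c,M)=0$, and symmetrically for $\Cp^-$.

Conversely, assume that all capacities vanish, and let $u\in L^\infty(\Omega)$ be an entropy solution in $\Omega\setminus E$. Given $k\in\R$, take $M>\max\{k,\|u\|_{L^\infty}\}$ and run the scheme with $F=E$ and $c=k$. We have $\int(w_\tau(t,x)-k)\,dx\leq m_\tau\to0$ for every $t$, so $w_\tau\to k$ in $L^1_{\rm loc}$. Passing to the limit in \eqref{cutoff} gives $\Div A(u\vee k)\leq0$ in $\Omega$. The other inequality in \eqref{entropy} follows in the same way from $\Cp^-$.
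\end{proof}

We conclude with a lower bound. Given a unit vector $e$, write $z=z'+se$ with $z'\in e^\perp$.

\begin{lemma}[Flux through a graph]\label{l:graph}
Let $F$ be compact, $c<M$ and $\kappa_1,\kappa_2>0$. Suppose that for each $\tau>0$ there is a Lipschitz function $G:e^\perp\to\R$ such that, with $\psi(z)=s-G(z')$,
$$a(v)\cdot\nabla\psi\geq\kappa_1\ \text{ a.e., for all }v\in[c,M],\qquad
\cH^d\big(\{z':z'+G(z')e\in N_{\tau/2}(F)\}\big)\geq\kappa_2 .$$
Then $\Cp^+(F;c,M)\geq\kappa_1\kappa_2(M-c)$.
\end{lemma}

\begin{proof}
Let $\beta=1$ on $(-\infty,0]$ and $\beta=0$ on $[1,\infty)$, with $\beta$ affine in between. Let $\zeta(t)$ be smooth and non-increasing, equal to $1$ up to the last time of $\overline{N_1(F)}$, and zero for large $t$. Test $\Div(A(w_\tau)-A(c))$ with $\zeta\,\beta(2\psi/\tau)$. The term containing $\zeta'$ is non-negative, so
$$m_\tau\geq\frac2\tau\int_{\{0<\psi<\tau/2\}}\zeta\,\big(A(w_\tau)-A(c)\big)\cdot\nabla\psi\,dz
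\geq\frac{2\kappa_1}\tau\int_{\{0<\psi<\tau/2\}}\zeta\,(w_\tau-c)\,dz .$$
By \eqref{full}, the last integral is at least $\kappa_2(M-c)\tau/2$.
\end{proof}

\section{Rectifiability of sources for general fluxes}

Theorem \ref{t:main}(i) will follow from Section \ref{s:cap} and the next result.

\begin{theorem}\label{t:rect}
Let $f\in C^1$ be nondegenerate, and let $u$ be a supersolution in $\Omega$ with values in $[c,M]$. Set
$$I=[c-1,M+1],\qquad\lambda=\int_I\Div A(u\wedge v)\,dv .$$
Then $\lambda(F)=0$ for every purely unrectifiable Borel set $F\subset\Omega$ of $\sigma$-finite $\cH^d$ measure.
\end{theorem}

The levels $v\in[M,M+1]$ show that $\Div A(u)\leq\lambda$. If $u$ is an entropy solution, $\lambda$ is the dissipation of the entropy $u^2/2$. The set where $\lambda$ has positive upper $d$-density has $\sigma$-finite $\cH^d$ measure, and $\cH^d\ll\lambda$ on it \cite[Theorem 6.9]{Ma}. The theorem thus implies that this set is rectifiable.

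We first describe the blow-ups. Let $H:I\to[0,\infty)$ be Lipschitz, with $H(c-1)=0$ and $\int_IH=1$. Denote by $\cS_H$ the class of pairs $(U,\Lambda)$, where $U:\R^{1+d}\to[c,M]$ is measurable and $\Lambda\geq0$ is a Radon measure, such that
\begin{equation}\label{split}
\Div A(U\wedge v)=H(v)\Lambda\qquad\text{for all }v\in I .
\end{equation}
This class is invariant under translations and under the dilations $U_r(y)=U(ry)$, $\Lambda_r(B)=r^{-d}\Lambda(rB)$. Each such $U$ is a supersolution. By \eqref{growth} and Theorem \ref{t:panov}, $\cS_H$ is sequentially compact for the $L^1_{\rm loc}$ convergence of $U$ and the weak convergence of $\Lambda$.

\begin{proposition}[Split states]\label{p:split}
Assume \eqref{ND}. There are a non-empty open cone $\Gamma$ and a constant $c_0>0$ such that, for all $(U,\Lambda)\in\cS_H$, $z\in\spt\Lambda$ and $R>0$,
$$\spt\Lambda\cap(z\pm\Gamma)=\emptyset,\qquad\Lambda(B_R(z))\geq c_0R^d .$$
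\end{proposition}

\begin{proof}
\emph{Step 1: monotonicity.} Let $v$ be an interior point of $I$ at which $H$ is differentiable. Taking the right derivative in \eqref{split} gives
\begin{equation}\label{kinetic}
a(v)\cdot\nabla\one_{\{U>v\}}=H'(v)\Lambda .
\end{equation}
Set $b(v)=a(v)$ if $H'(v)\geq0$, and $b(v)=-a(v)$ otherwise. Then $\one_{\{U>v\}}$ is non-decreasing in the direction $b(v)$.

Let $p<q$ be in $I$. By \eqref{ND} and the continuity of $a$, there are differentiability points $q>v_0>\dots>v_d>p$ of $H$ such that the vectors $a(v_i)$ form a basis. The cone
$$\Gamma(p,q)=\Big\{\sum_is_i\,b(v_i):s_i>0\Big\}$$
is open and does not depend on $(U,\Lambda)$. Moving first along $b(v_0)$, then along $b(v_1)$, and so on, we find that for every $e\in\Gamma(p,q)$
\begin{equation}\label{chain}
U(y)\geq q\ \Longrightarrow\ U(y+e)>p\qquad\text{for a.e. }y .
\end{equation}
If $\Lambda=0$, the coefficients $s_i$ may have either sign. Then \eqref{chain} holds for all $e\in\R^{1+d}$ and all $p<q$, so $U$ is constant.

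\emph{Step 2: the cone.} Since $H$ is Lipschitz and not constant, there are interior points $p_1<p_2<p_3<p_4$ at which $H'$ exists and is non-zero. Let $z\in\spt\Lambda$. By \eqref{kinetic}, both $\{U>p_4\}$ and $\{U\leq p_1\}$ have positive measure in every neighbourhood of $z$. Hence \eqref{chain} and Fubini's theorem give
\begin{equation}\label{twocones}
U>p_3\ \text{ a.e. in }z+\Gamma(p_3,p_4),\qquad U<p_2\ \text{ a.e. in }z-\Gamma(p_1,p_2).
\end{equation}
Set $\Gamma=\Gamma(p_3,p_4)$. By \eqref{kinetic} with $v=p_3$, the measure $\Lambda$ vanishes in $z+\Gamma$. This holds for every $z\in\spt\Lambda$, so the support also avoids $z-\Gamma$.

\emph{Step 3: the lower bound.} If it fails, translating and dilating gives $(U_j,\Lambda_j)\in\cS_H$ with $0\in\spt\Lambda_j$ and $\Lambda_j(B_1)\to0$. Dilate again by $r_j=\Lambda_j(B_1)^{1/(2d)}$. The new measures have mass $r_j^d\to0$ in $B_{1/r_j}$, so a subsequence converges to a pair $(U,0)\in\cS_H$. By Step 1, $U$ is constant. By \eqref{twocones}, $U\geq p_3$ on one open cone and $U\leq p_2$ on another. This is a contradiction.
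\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rect}]
Let $\mu_v=\Div A(u\wedge v)$, and disintegrate $\mu_v(dz)\,dv=\sigma_z(dv)\,\lambda(dz)$, where the $\sigma_z$ are probability measures on $I$. Call $z$ \emph{good} if $\limsup_{r\to0}r^{-d}\lambda(B_r(z))>0$ and if, for every $g\in C(I)$, it is a $\lambda$-Lebesgue point of $y\mapsto\int g\,d\sigma_y$. The second condition holds $\lambda$-a.e. Fix a good point and translate it to the origin.

\emph{Step 1: blow-ups are split states.} By \eqref{growth} and Theorem \ref{t:panov}, every sequence $r\to0$ has a subsequence along which $(u_r,\lambda_r)$ converges to some $(U,\Lambda)$. The Lebesgue point property and \eqref{growth} give
$$-\int_Ig(v)\int A(U\wedge v)\cdot\nabla\varphi\,dy\,dv=\int_Ig\,d\sigma_0\int\varphi\,d\Lambda,\qquad g\in C(I),\ \varphi\in C_c^\infty .$$
At least one blow-up has $\Lambda\neq0$. Hence $\sigma_0$ has a Lipschitz density $H$, which vanishes on $[c-1,c]$. It follows that every blow-up belongs to $\cS_H$. Let $\Gamma$ and $c_0$ be given by Proposition \ref{p:split}.

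\emph{Step 2: the lower density is positive.} Take a continuous, radially non-increasing $\varphi$ with $\one_{B_1}\leq\varphi\leq\one_{B_2}$, and set $\Theta(r)=\int\varphi\,d\lambda_r$. Then $\Theta$ is continuous and $r^d\Theta(r)$ is non-decreasing. Fix $0<\eps<\min\{c_0,\limsup_{r\to0}\Theta(r)\}$.

Suppose that $\Theta(r_j)\to0$ for some $r_j\to0$. Let $s_j$ be the largest radius below $r_j$ with $\Theta(s_j)=\eps$. Then $\Theta\leq\eps$ on $[s_j,r_j]$. Moreover $r_j/s_j\to\infty$, because $\eps s_j^d\leq\Theta(r_j)r_j^d$. A blow-up along $s_j$ therefore has $\Lambda\neq0$ and $\Lambda(B_R)\leq\eps R^d$ for all $R\geq1$. For large $R$ this contradicts Proposition \ref{p:split}. Thus $\liminf_{r\to0}\Theta(r)>0$.

\emph{Step 3: conclusion.} By Step 2, the origin lies in the support of every blow-up $\Lambda$. Hence $\Lambda(\pm\Gamma)=0$, and also $\Lambda(\{0\})=0$ by \eqref{growth}. Choose a rational line $V$ and a rational $s$ such that the closure of $\mathcal C(0,V,s)$ lies in $\Gamma\cup(-\Gamma)\cup\{0\}$. We have shown that each good point $z$ has rational $V$ and $s$ with
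\begin{equation}\label{emptycone}
\lambda\big(B_r(z)\cap\mathcal C(z,V,s)\big)=o(r^d).
\end{equation}

Now suppose that $\lambda(F)>0$. Since $\lambda\ll\cH^d$, we may pass to a subset and assume that $0<\cH^d(F)<\infty$ and $\cH^d(F\cap B)\leq C\lambda(B)$ for all Borel sets $B$. Then $\cH^d$-a.e.\ point of $F$ satisfies the conclusion of Lemma \ref{l:cone} for all rational $V$ and $s$, and is good. This contradicts \eqref{emptycone}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(i)]
Removability is local and passes to closed subsets, so we may assume that $E$ is compact.

Let $E$ be purely unrectifiable, and take $w$ from Proposition \ref{p:cap}(i). The measure $\Div A(w)$ is supported in $E$, so it vanishes by Theorem \ref{t:rect}. Hence $\Cp^+(E;c,M)=0$, and symmetrically $\Cp^-(E;c,M)=0$. By Theorem \ref{t:cap}, $E$ is removable.

Now let $\cH^d(E\cap\Sigma)>0$ for a $C^1$ hypersurface $\Sigma$. Pick $z_0\in\Sigma$ such that $E\cap\Sigma$ has positive measure in every neighbourhood of $z_0$, and let $e$ be a unit normal at $z_0$. By \eqref{ND}, possibly after changing the sign of $e$, we have $e\cdot a\geq2\kappa_1>0$ on some interval $[c,M]$. Near $z_0$, the surface $\Sigma$ is the graph over $e^\perp$ of a function with Lipschitz constant at most $\kappa_1/\max_{[c,M]}|a|$. Extend this function to $e^\perp$ with the same constant. Lemma \ref{l:graph} gives $\Cp^+(E;c,M)>0$, so $E$ is not removable.
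\end{proof}

Part (ii) of Theorem \ref{t:main} is proved in Appendix \ref{a:deg}.

\section{Removability for the Burgers equation}

In this section $f$ is given by \eqref{burgers}.

\subsection{A potential estimate}
Theorem \ref{t:burgers}(i) is a consequence of the following bound.

\begin{proposition}\label{p:wolff}
There is $\eta=\eta(d)>0$ with the following property. Let $g\geq0$ be smooth and compactly supported in $\{0<t<1\}$, and assume that
$$\sum_{k\geq0}\omega_k^\gamma\leq\eta,\qquad\text{where}\quad\omega_k=\sup_z\,2^{kd}\int_{B_{2^{-k}}(z)}g .$$
Then the entropy solution of $\Div A(u)=g$ which vanishes for $t\leq0$ satisfies $0\leq u\leq1$.
\end{proposition}

\begin{proof}
We first localize Theorem \ref{t:SS}. Since $a(v)=(1,v,\dots,v^d)$, we have $a(v+c)=L_c\,a(v)$ for a lower triangular matrix $L_c$ with unit diagonal. The map $w\mapsto w\circ L_c-c$ preserves entropy solutions, and $L_c$ preserves each time slice and its volume. So Theorem \ref{t:SS} also holds for perturbations of any constant $c$.

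Fix $(t,x)$ and consider the cone $D=\{(s,y):|y-x|<d\,(t-s)\}$, with time slices $D_s$. Note that $|f'|\leq d$ on $[0,1]$. Let $0\leq w\leq1$ solve \eqref{CL} between times $s_0$ and $t$, and let $c\geq0$. Comparison with the solution whose datum is $c+\one_{D_{s_0}}(w(s_0)-c)_+$ gives
\begin{equation}\label{localSS}
w(s)\leq c+C\Big((s-s_0)^{-d}\int_{D_{s_0}}(w(s_0)-c)_+\,dy\Big)^\gamma\quad\text{in }D_s,\qquad s_0<s<t .
\end{equation}

Clearly $u\geq0$. The norm $\|u(t)\|_{L^\infty}$ grows at rate at most $\|g\|_{L^\infty}$, and it does not grow after time $1$. It therefore suffices to show that, for $T\leq1$, the bound $u\leq1$ up to time $T$ implies $u\leq\frac12$ up to time $T$.

Let $(t,x)$ be a Lebesgue point of $u$ with $t<T$. Set $t_k=t-2^{-k}$, and let $u_k\leq u$ be the solution whose source is switched off at time $t_k$. We claim that
$$u_k\leq c_k\ \text{ in }D\cap\{s\geq t_{k+1}\},\qquad\text{where }c_0=0,\quad c_{k+1}=c_k+C\omega_k^\gamma .$$
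For $k=0$ this holds because $t_0<0$. If it holds for $k$, then $L^1$ stability in $D$ gives
$$\int_{D_{t_{k+1}}}(u_{k+1}-c_k)_+\,dy\leq\int_{D_{t_{k+1}}}|u_{k+1}-u_k|\,dy\leq\int_{D\cap\{s>t_k\}}g\leq C2^{-kd}\omega_k .$$
Apply \eqref{localSS} to $u_{k+1}$ with $s_0=t_{k+1}$. Since $t_{k+2}-t_{k+1}=2^{-k-2}$, the claim follows for $k+1$.

Finally, $u\leq u_k+2^{-k}\|g\|_{L^\infty}$ up to time $t$. Averaging over $D\cap\{s\geq t_{k+1}\}$ and letting $k\to\infty$ gives $u(t,x)\leq C\eta$. This is at most $\frac12$ if $\eta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:burgers}(i)]
Passing to a subset and translating, we may assume that $E\subset\{0<t<1\}$. We have $\sum_k\theta(2^{-k})^\gamma<\infty$. Let $\nu$ be a small multiple of the measure from Lemma \ref{l:frostman}, so that all its sufficiently fine mollifications $g$ satisfy the assumptions of Proposition \ref{p:wolff}.

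Given $\tau$, choose $g$ supported in $N_\tau(E)$. The corresponding $u$ is at most $1$ and is an entropy solution outside $\spt g$. By \eqref{cutoff} with $c=0$ and $M=1$, we get $u\leq w_\tau$. Comparing masses at a large time gives $m_\tau\geq\int g=\nu(E)$. Hence $\Cp^+(E;0,1)>0$, and $E$ is not removable.
\end{proof}

\subsection{Sharpness in one space dimension}
From now on $d=1$. The next lemma improves on subadditivity. The mass emitted by an earlier set raises the background seen by a later one, and it has to be paid for only once.

\begin{lemma}[Wake estimate]\label{l:wake}
Let $\eps,\ell>0$, $t_0\in\R$, and let $Y$ be an affine function of $t$ with slope $v<M$. Suppose that, in the coordinates $\tilde t=(t-t_0)/\ell$ and $\tilde x=(x-Y(t))/(\eps\ell)$, the compact sets $F_1,F_2$ satisfy
$$F_1\subset(-0.1,0.1)^2,\qquad F_2\subset P:=\{|\tilde t-1|<0.1,\ |\tilde x-\tilde t-1|<0.2\}.$$
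Then
$$\Cp^+(F_1\cup F_2;v,M)\leq\max\big\{\Cp^+(F_1;v,M),\,4\eps^2\ell\big\}+\Cp^+(F_2;v+\eps,M).$$
\end{lemma}

\begin{proof}
Take $\tau$ so small that $\overline{N_{\sqrt\tau}(F_1)}$ and $\overline{N_{\sqrt\tau}(F_2)}$ satisfy the same inclusions. We write all schemes in the new coordinates and in the unknown $(u-v)/\eps$, and we drop the tildes. The equation is unchanged, and masses are now measured in units of $\eps^2\ell$. So we may take $v=0$ and $\eps=\ell=1$.

\emph{Step 1: the wake.} Let $u$ be the scheme for $F_1$ with one additional jump: at time $0.1$ we add the mass $(4-m_\tau(F_1;0,M))_+$, spread uniformly over $(-0.1,0.1)$. The final mass of $u$ is $m=\max\{m_\tau(F_1;0,M),4\}$. We claim that $u\geq1$ in $P$.

The flux is non-negative, so $u=0$ for $x<-0.1$. The primitive $\Phi(t,x)=-\int_x^\infty u(t,y)\,dy$ evolves between jumps by the Hopf--Lax formula. At each jump time $s\in[-0.1,0.1]$ it does not increase, and it is unchanged for $x\geq0.1$. Hence, for $t>0.1$,
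$$\Phi(t,x)=\min\Big\{0,\ \min_s\,\inf_{y\leq0.1}\Big(\Phi(s+,y)+\frac{(x-y)^2}{2(t-s)}\Big)\Big\}.$$
In $P$ we have $1.7<x<2.3$. The choice $s=0.1$, $y=-0.1$ gives $\Phi\leq-4+2.4^2/1.6<0$ there. Each function in the inner infimum has $x$-derivative $(x-y)/(t-s)\geq1.6/1.2>1$ in $P$. So $u=\partial_x\Phi\geq1$ in $P$.

\emph{Step 2: the cost of $F_2$.} Let $\bar u\geq u$ undergo the same jumps as $u$, and in addition be replaced by $\bar u\vee M$ on the reset sets of $F_2$. Then $\bar u$ dominates the scheme for $F_1\cup F_2$. So it suffices to show that the additional resets add a mass of at most $m_\tau(F_2;1,M)$, and then to let $\tau\to0$. If $M\leq1$, they add nothing by Step 1.

Let $M>1$, and let $w\geq1$ be the scheme for $F_2$ with background $1$. In the variable $y=x-t$, the function $w-1$ has non-negative flux. So $w=1$ near the bottom and near the left side of $P$, and $(w-\bar u)_+$ vanishes there. Between resets, Lemma \ref{l:kato} gives
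$$\partial_t(w-\bar u)_++\partial_y\Big[\Big(\frac{w+\bar u}{2}-1\Big)(w-\bar u)_+\Big]\leq0 .$$
The flux is non-negative in $P$, and resets do not increase $(w-\bar u)_+$. Hence $w\leq\bar u$ in $P$. Each reset therefore adds no more mass to $\bar u$ than to $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:burgers}(ii)]
The set will be
$$E=\overline{\{(t,X(t)+y):t\in T,\ y\in K\}},$$
where $K\subset\R$ is compact, $X:[0,1)\to\R$ is bounded and Borel, and $T\subset[0,1)$ is a Borel set with $|T|\geq\frac12$. The set $K$ makes $E$ large, and the function $X$ makes it removable.

\emph{Step 1: the set $K$.} For $j\geq1$ let $\ell_j=100^{-j}$ and $\theta_j=\theta(\ell_j)$. Then $\sum_j\theta_j^{1/2}=\infty$ and $\theta_j\leq C\theta_{2j}$. The latter gives $\theta_i\leq C(1+j-i)^C\theta_j$ for $i\leq j$.

Set $\delta_1=1$. Let $\delta_{j+1}=\delta_j/2$ if $\delta_j>\theta_j$, and $\delta_{j+1}=\delta_j$ otherwise. By induction,
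$$\frac{\theta_j}2\leq\delta_j\leq\max\Big\{2^{1-j},\ \max_{i<j}2^{i+1-j}\theta_i\Big\}\leq C\theta_j .$$
In particular $\sum_j\delta_j^{1/2}=\infty$, and $\delta_j$ decays at most polynomially.

Let $K$ be the set of sums $\sum_jb_j\ell_j^2$ with $b_j\in\{0,1\}$, where $j$ ranges over the indices with $\delta_{j+1}<\delta_j$. Let $\kappa$ be the law of this sum when the $b_j$ are independent fair bits. Fixing $b_i$ for $i<j$ splits $K$ into $1/\delta_j$ \emph{pieces of generation $j$}. These have mass $\delta_j$, diameter at most $\sum_{i\geq j}\ell_i^2$, and mutual distance greater than $2\ell_j^2$. If $\ell_{j+1}^2<r\leq\ell_j^2$, an interval of length $2r$ thus has $\kappa$-measure at most
$$\delta_j\leq C\theta_{2j+2}\leq C\theta(r).$$
The image of $\one_T\,dt\otimes\kappa$ under $(t,y)\mapsto(t,X(t)+y)$ therefore gives mass at most $Ch(r)$ to every ball of radius $r\leq1$. By Lemma \ref{l:frostman}, $\cH^h(E)>0$ for any choice of $X$ and $T$.

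\emph{Step 2: the function $X$.} By \emph{intervals of generation $j$} we mean the intervals $[i\ell_j,(i+1)\ell_j)\subset[0,1)$. Start from $X^0=0$ and $J_0'=1$. For $p\geq1$ we choose integers $J_{p-1}'<J_p<J_p'$ and a function $X^p$ which is affine on each interval of generation $J_p'$. We describe the step for odd $p$. For even $p$, apply the same step to $-X^{p-1}$ and change the sign of the result.

Write $J=J_p$ and $\eps_j=\delta_j^{1/2}/p$. On each interval of generation $J$, let $X_J$ have slope $-p$ and agree with $X^{p-1}$ at the left endpoint. For $j\geq J$, each interval of generation $j$ has $100$ children. Set $X_{j+1}=X_j$ on the first $99$. On the last one, $[t',t'+\ell_{j+1})$, set
$$X_{j+1}(t)=X_j(t)+2\eps_j\ell_j+\eps_j(t-t').$$
Thus $|X_{j+1}-X_j|\leq3\eps_j\ell_j$. We take $J$ so large that, for all $j\geq J$,
\begin{equation}\label{Jlarge}
\ell_j\leq\eps_j,\qquad\sup|X_j-X^{p-1}|\leq2^{-p}\ell_{J_{p-1}'}^2 .
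\end{equation}

The slope of $X_j$ at $t$ is $-p+\sum_{J\leq i<j}\eps_i\chi_i(t)$, where the $\chi_i$ are independent Bernoulli variables of mean $1/100$ on $[0,1)$. Since $\sum_i\eps_i=\infty$, the slope tends to $+\infty$ for a.e.\ $t$. Choose $J'=J_p'$ so that the set $T_p$ where $X_{J'}$ has slope at least $p$ satisfies $|T_p|\geq1-2^{-p-1}$. Put $X^p=X_{J'}$.

Finally, set $T=\bigcap_pT_p$ and $X=\lim_pX^p$. Then $|T|\geq\frac12$, and \eqref{Jlarge} gives $\sup|X-X^p|\leq\ell_{J_p'}^2$.

\emph{Step 3: the capacity of $E$.} Fix an odd $p$ and keep the notation of Step 2. For $J\leq j\leq J'$, a \emph{cell} $Q=(I,K')$ consists of an interval and a piece, both of generation $j$. Let $v_Q$ be the slope of $X_j$ on $I$, and let $E_Q$ be the closure of $\{(t,X(t)+y):t\in I\cap T,\ y\in K'\}$. For $t\in I$ and $y,y_0\in K'$ we have
\begin{equation}\label{thin}
|X(t)+y-X_j(t)-y_0|\leq\sum_{i\geq j}(3\eps_i\ell_i+\ell_i^2)+\ell_{J'}^2\leq6\eps_j\ell_j .
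\end{equation}
We prove by downward induction on $j$ that
\begin{equation}\label{induction}
\Cp^+(E_Q;v_Q,p)\leq800\,p^{-2}\delta_j\ell_j .
\end{equation}
If $j=J'$, then either $v_Q\geq p$ or $E_Q=\emptyset$, so the capacity is zero.

Let $j<J'$. We may assume that $v_Q<p$. The piece $K'$ contains $\delta_j/\delta_{j+1}$ pieces of generation $j+1$. Fix one of them, $K''$, and a point $y_0\in K''$. Let $Q_1,\dots,Q_{100}$ be the cells formed by $K''$ and the children of $I$, in order. Their slopes all equal $v_Q$, except for $v_{Q_{100}}=v_Q+\eps_j$.

Use the coordinates of Lemma \ref{l:wake} with $\eps=\eps_j$, $\ell=\ell_j$, $t_0=\min I$, and $Y$ the affine extension of $X_j|_I+y_0$. By \eqref{thin} at generation $j+1$,
$$E_{Q_1}\subset[0,0.01]\times[-0.06,0.06],\qquad
E_{Q_{100}}\subset\{0.99\leq\tilde t\leq1,\ |\tilde x-\tilde t-1.01|\leq0.06\}.$$
So the lemma applies to this pair of sets. Moreover, since $\delta_j\leq2\delta_{j+1}$,
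$$4\eps_j^2\ell_j\leq800\,p^{-2}\delta_{j+1}\ell_{j+1}.$$
Using subadditivity for the other $98$ cells, together with the induction hypothesis, we get
$$\Cp^+\Big(\bigcup_{i=1}^{100}E_{Q_i};v_Q,p\Big)\leq100\cdot800\,p^{-2}\delta_{j+1}\ell_{j+1}=800\,p^{-2}\delta_{j+1}\ell_j .$$
Summing over $K''$ proves \eqref{induction}.

There are $(\delta_J\ell_J)^{-1}$ cells of generation $J$, and all have slope $-p$. Therefore $\Cp^+(E;-p,p)\leq800\,p^{-2}$ for every odd $p$. By Proposition \ref{p:cap}(ii), $\Cp^+(E;c,M)=0$ for all $c<M$. The even values of $p$ and the symmetry $(x,u)\mapsto(-x,-u)$ give the same conclusion for $\Cp^-$. By Theorem \ref{t:cap}, $E$ is removable.
\end{proof}

\appendix

\section{Degenerate fluxes}\label{a:deg}

Here we prove Theorem \ref{t:main}(ii). Suppose that $\xi\cdot a=0$ on an interval $[c,M]$ for some unit vector $\xi$. The unit vector $e=a(c)/|a(c)|$ is orthogonal to $\xi$. Decreasing $M$, we may assume that $e\cdot a\geq\frac12$ on $[c,M]$.

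Let $K$ be a copy of the four-corner Cantor set in the plane spanned by $\xi$ and $e$, rotated so that its orthogonal projection onto $\R\xi$ is an interval $S$. Let $E$ be the product of $K$ with a unit cube in the orthogonal complement of that plane.

For each $j$, the set $E$ is covered by $4^{jd}$ cubes of side $4^{-j}$, so $\cH^d(E)<\infty$. Almost every projection of $K$ onto a line of its plane is null. Hence almost every projection of $E$ onto a hyperplane is null, and $E$ is purely unrectifiable \cite[Theorem 18.1]{Ma}.

Given $\tau>0$, there is a piecewise affine Lipschitz function $g$ whose graph over $\R\xi$ lies within $\tau/2$ of $K$ above at least half of $S$. Take $G(z')=g(\xi\cdot z')$ in Lemma \ref{l:graph}. However large $g'$ is,
$$a(v)\cdot\nabla\psi=a(v)\cdot e-g'\,a(v)\cdot\xi\geq\tfrac12\qquad\text{for }v\in[c,M].$$
Thus $\Cp^+(E;c,M)\geq|S|(M-c)/4>0$, and $E$ is not removable. \qed

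\end{document}
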